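\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\BR}{{\mathbb{R}}}
\newcommand{\BP}{{\mathbb{P}}}
\newcommand{\BE}{{\mathbb{E}}}
\newcommand{\gC}{\Gamma}
\newcommand{\gL}{\Lambda}
\newcommand{\gO}{\Omega}
\newcommand{\gD}{\Delta}
\newcommand{\gd}{\delta}
\newcommand{\ga}{\alpha}
\newcommand{\gep}{\epsilon}
\newcommand{\be}{\mathbf{e}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\title{A sublinear bound for the rank of higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
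In real rank at least two, the number of generators of an irreducible lattice is bounded by its covolume divided by an explicit power of the logarithm of the covolume. Nothing is assumed about torsion, injectivity radius, congruence subgroups or property (T).
\end{abstract}

\maketitle

\section{The main result and related estimates}

Let $d(\gC)$ be the least number of elements that generate a group $\gC$. Gelander \cite{Ge2} proved that every irreducible lattice $\gC$ in a connected semisimple Lie group $G$ with no compact factors satisfies
\begin{equation}\label{eq:linear}
 d(\gC)\le C(G)\,\vol(\gC\backslash G).
\end{equation}
Linear growth does occur in $\SO(m,1)$. We show that in higher rank a power of the logarithm can be saved, for all irreducible lattices at once.

Throughout, $G$ is a connected center-free semisimple Lie group with no compact factors, of real rank $r\ge2$. Let $n$ be the number of indivisible positive restricted roots, and put
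$$
 \nu=r+2n.
$$

\begin{thm}\label{thm:main}
For every $\kappa<(1-\frac1r)(\nu-3)$ there is a constant $C=C(G,\kappa)$ such that every irreducible lattice $\gC\le G$ of covolume $v$ satisfies
$$
 d(\gC)\le C\,\frac{v}{(\log(2+v))^{\kappa}}.
$$
\end{thm}

The case of finite center follows by passing to the adjoint group. Since $n\ge r$, every $\kappa<\frac32(r-1)$ is allowed. For split groups $\nu=\dim G$, so we may take any $\kappa<5/2$ for $\SL_3(\BR)$ and any $\kappa<8$ for $\SL_4(\BR)$.

Let $X$ be the symmetric space of $G$ and $M=\gC\backslash X$. Ab\'ert, Gelander and Nikolov \cite{AGN} conjectured that $d(\gC)=o(v)$ in simple groups of higher rank. Fr\k{a}czyk, Mellick and Wilkens \cite{FMW} proved this for torsion free lattices. Slutsky \cite{Sl} proved it for every sequence of irreducible lattices, with or without torsion, for which $M$ converges to $X$ in the sense of Benjamini--Schramm. That convergence is automatic for simple $G$ \cite{ABB}, by the Stuck--Zimmer theorem \cite{SZ}, from which Machado and Yifrach \cite{MY} have now removed property (T). These statements give no rate.

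The best rate known to us that applies to uniform lattices is also due to Slutsky \cite{Sl}. If $M$ is a manifold whose injectivity radius is everywhere at least $R$, and $R$ is large, then
\begin{equation}\label{eq:slutsky}
 d(\gC)\le C\,v\,R^{-(r-1)/2}(\log R)^2 .
\end{equation}
As $R=O(\log v)$, this saves at most $(\log v)^{(r-1)/2}$. Theorem \ref{thm:main} has no hypothesis on $M$, and its limiting exponent is at least three times as large. We also improve \eqref{eq:slutsky} as a function of $R$. Let $M_{<R}$ be the image in $M$ of the set of points that some nontrivial element of $\gC$ moves by less than $2R$.

\begin{thm}\label{thm:radius}
For every $\theta<\nu-3$ there are $\gep,C>0$, depending on $G$ and $\theta$, with the following property. If $\gC\le G$ is an irreducible lattice of covolume $v$, and $\vol(M_{<R})\le\gep\,\vol(M)$ for some $R\ge1$, then $d(\gC)\le C\,v\,R^{-\theta}$.
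\end{thm}

Theorem \ref{thm:main} cannot be deduced from Theorem \ref{thm:radius} and the known bounds on the thin part. For arbitrary lattices in a simple $G$ and fixed $R$, Gekhtman, Machado, Solan and Yifrach \cite{GMSY} bound the relative volume of $M_{<R}$ by $O((\log^*v)^{-1/8})$, where $\log^*$ is the iterated logarithm. Our argument improves this too.

\begin{thm}\label{thm:thin}
There is $C=C(G)$ such that for every irreducible lattice of covolume $v\ge16$ and every $R\ge1$,
$$
 \frac{\vol(M_{<R})}{\vol(M)}\le e^{CR}\,\frac{(\log\log v)^r}{(\log v)^{r-1}}.
$$
\end{thm}

Thus, for large $v$, most points of $M$ have injectivity radius at least $c\log\log v$.

We do not claim that these exponents are sharp. For nonuniform lattices in simple groups, Lubotzky and Slutsky \cite{LS} proved the much stronger bound $d(\gC)=O(\log v)$, and the same is expected for uniform lattices. We do not prove that bound, or even $d(\gC)=O(v^{1-c})$; see Remark \ref{rem:GS}.

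\medskip

\noindent{\bf About the proof:} We first show that a set of diameter about $(\log v)^{1-1/r}$, placed at random in $\gC\backslash G$, embeds up to a small fraction of its volume. This asks much less than a large injectivity radius. Frequent self-overlaps would force a function that is almost invariant under a minimal parabolic subgroup to be almost invariant under $G$, against the spectral gap. The mechanism is contraction along the walls of a Weyl chamber, as in Margulis' factor theorem \cite{Ma} and in \cite{SZ}. The last step resembles one in \cite{GMSY}.

Then, following \cite{FMW,Sl}, we take generators from pairs of nearby points of a sparse Poisson process. The new feature is a hierarchy of processes, each of which replaces the edges of the previous level by paths of length two. The gain at each level comes from the pole of Harish-Chandra's $\mathbf c$-function at the origin. The spectral gap lets us discard a small proportion of the space, so torsion and cusps need no separate treatment.

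\section{The proof}

\subsection{Notation and background}
The letters $c,C,C_1,\dots$ denote positive constants that depend only on $G$, unless stated otherwise. The values of $c$ and $C$ may change from line to line, and $C_1,C_2,\dots$ are local to each proof.

Identify $G$ with $\Ad(G)$ and denote its simple factors by $G_i$. Fix an Iwasawa decomposition $G=KAN$ and the associated inner product on $\mathfrak g$. Let $N^-$ be opposite to $N$ and let $P=Z_K(A)AN$. Let $\Pi$ be the set of simple roots and $\rho$ the half sum of the positive roots, counted with their multiplicities $m_\ga$. For $g$ in the open conull set $N^-P$ write $g=u(g)p(g)$. With $H(g)$ the Cartan projection, set
$$
 |g|=\rho(H(g)),\qquad \gD(g)=\min_{\ga\in\Pi}\ga(H(g)),\qquad B_s=\{g:|g|\le s\}.
$$
Both functions are bi-$K$-invariant and invariant under inversion, and $|g|$ is comparable to the distance from $K$ to $gK$ in $X$. Multiplying $h$ by $g$ on either side changes $H(h)$, and hence $\gD(h)$, by at most $C|g|$.

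Let $\tau$ be the representation of $G$ on $\bigwedge^{\dim N}\mathfrak g$, and let $\be$ be a unit vector spanning $\bigwedge^{\dim N}\mathfrak n$. The stabilizer of $\BR\be$ is $P$. The vector $\be$ has weight $2\rho$, and every weight on $\be^\perp$ is $2\rho$ minus a nonempty sum of positive roots. Hence $\|\tau(g)\|=e^{2|g|}$, so that $|gh|\le|g|+|h|$ and $B_sB_t=B_{s+t}$.

In polar coordinates Haar measure has density $\prod_{\ga>0}\sinh^{m_\ga}\ga(H)$. Fix a small $c_0>0$ and put $Z_s=\{g\in B_s:\gD(g)\ge c_0s\}$. Then
\begin{equation}\label{eq:vol}
 c\,s^{r-1}e^{2s}\le\vol(Z_s)\le\vol(B_s)\le C\,s^{r-1}e^{2s}\qquad(s\ge1).
\end{equation}

Let $\gC$ be an irreducible lattice of covolume $v$, let $\gO=\gC\backslash G$, and let $m=\vol/v$ be the invariant probability measure on $\gO$. Write $\gC_x$ for the stabilizer of $x\in\gO$, so that $\gC_{xh}=h^{-1}\gC_xh$, and put $R_gf(x)=f(xg)$. The left invariant Riemannian distance $\dist$ on $G$ descends to $\gO$, and right translation by $g$ is $e^{2|g|}$-Lipschitz. We write $\|f\|_\Lip$ for the sum of $\sup|f|$ and the Lipschitz constant of $f$.

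\begin{lem}\label{lem:GK}
For a Haar random $k\in K$ and $\ell\ge1$,
\begin{itemize}
\item[(i)] $\BP\big(|\langle\tau(k)\be,\be\rangle|\le e^{-2\ell}\big)\ge c\,\ell^{n-1}e^{-\ell}$;
\item[(ii)] $\BP\big(|u(k)|\ge\ell\big)\le Ce^{-c\ell}$.
\end{itemize}
\end{lem}

\begin{proof}
For $u\in N^-$ let $t(u)=\frac12\log\|\tau(u)\be\|\ge0$. This is $\rho$ of the Iwasawa projection of $u$. The law of $u(k)$ is $e^{-2t(u)}du$. Since $\langle\tau(u)\be,\be\rangle=1$, we have $|\langle\tau(k)\be,\be\rangle|=e^{-2t(u(k))}$.

Let $\mu_0$ be the image of $e^{-t(u)}du$ under $t$. The Gindikin--Karpelevich formula \cite[Ch.~IV, Theorem 6.14]{He}, rewritten with the duplication formula, says that for $z>0$
$$
 \int e^{-zt}d\mu_0(t)=c\prod_\ga \mathrm B\Big(\frac{z_\ga}2,\frac{m_\ga}4+\frac{m_{2\ga}}2\Big)\,\mathrm B\Big(\frac{z_\ga+1}2,\frac{m_\ga}4\Big).
$$
Here $\ga$ runs over the $n$ indivisible positive roots, $z_\ga=z\langle\rho,\ga\rangle/\langle\ga,\ga\rangle$, and $\mathrm B(x,y)=\int_0^\infty e^{-xs}(1-e^{-s})^{y-1}ds$. So $\mu_0$ is the convolution of a nonzero positive measure with $n$ positive measures whose densities are bounded below on $[1,\infty)$. Therefore $\mu_0([\ell,\ell+1])\ge c\,\ell^{n-1}$ for large $\ell$. The probability in (i) equals $\int_\ell^\infty e^{-t}d\mu_0$, and (i) follows.

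Taking $z=1/2$ shows that the same integral is at most $Ce^{-\ell/2}$. Orbits of unipotent groups are closed, so $u\mapsto\tau(u)\be$ is a closed embedding, and the entries of $u$ are polynomials in $\tau(u)\be$. Thus $|u|\le C(1+t(u))$, which gives (ii).
\end{proof}

\subsection{A uniform spectral gap}
We use property $(\tau)$ for congruence subgroups in the following uniform form (\cite{Cl}; see also \cite[\S4]{EMMV} and \cite{Le}). Let $\mathbf G$ be a simply connected absolutely almost simple group over a number field $F$, and let $w$ be an archimedean place with $\mathbf G(F_w)$ noncompact. Then the representation of $\mathbf G(F_w)$ on $L^2_0(\mathbf G(F)\backslash\mathbf G(\mathbb A_F))$ has a spectral gap, bounded below in terms of the Lie group $\mathbf G(F_w)$ alone.

Property $(\tau)$ for all finite index subgroups of a higher rank lattice was established very recently in \cite{SG}, and we claim no priority for the next lemma. We prove it because we need a gap for each factor that is independent of the commensurability class. The underlying principle, that a finite cover of an expander has few small eigenvalues, is familiar from the study of unique games \cite{Ko}.

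\begin{lem}\label{lem:gap}
There is $\lambda=\lambda(G)>0$ such that for every $i$ and every $f\in L^2(\gO,m)$ of mean zero, the average of $\|R_hf-f\|^2$ over $h\in B_1\cap G_i$ is at least $\lambda\|f\|^2$.
\end{lem}

\begin{proof}
For simple $G$ this is property (T), so suppose that $G$ is not simple. By the arithmeticity theorem \cite{Ma} and the result just quoted, $\gC$ is commensurable to a lattice $\gC_0$ that satisfies the lemma with some $\lambda_0=\lambda_0(G)$. Functions on $\gO$ lift to finite covers, so we may assume that $\gC\le\gC_0$, with index $J$ say. We may also assume that $f$ is real and $\|f\|=1$.

Choose $j\ne i$. The group $G_j$ is ergodic on $\gO$. By the Howe--Moore theorem, for every $k$ there are $G_j$-translates $f_1,\dots,f_k$ of $f$ whose Gram matrix has operator norm at most $2$. For $x\in\gC_0\backslash G$ form the $J\times k$ matrix $\Phi(x)=J^{-1/2}(f_l(y))_{y,l}$, where $y$ runs over the fiber of $x$ in $\gO$. Put
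$$
 \Theta(x)=\big(\Phi(x)^{T}\Phi(x)\big)^{1/2}.
$$
This matrix does not depend on the ordering of the fiber. The mean of $\Theta^2$ is the Gram matrix, so $\int\|\Theta\|_{HS}^2=k$.

The map $\Phi\mapsto(\Phi^T\Phi)^{1/2}$ is $\sqrt2$-Lipschitz for the Hilbert--Schmidt norm \cite{AY}. Since $G_i$ commutes with $G_j$, for $h\in G_i$ we obtain
$$
 \int\|\Theta(xh)-\Theta(x)\|_{HS}^2\le2\sum_l\|R_hf_l-f_l\|^2=2k\|R_hf-f\|^2 .
$$
The mean $\overline\Theta$ is positive semidefinite, with operator norm at most $\sqrt2$. Each $\Theta(x)$ has rank at most $J$, so $\mathrm{tr}\,\overline\Theta\le\sqrt J\int\|\Theta\|_{HS}\le\sqrt{Jk}$. Hence $\|\overline\Theta\|_{HS}^2\le\sqrt{2Jk}$. Apply the gap for $\gC_0$ to the entries of $\Theta-\overline\Theta$. It shows that the average of $2k\|R_hf-f\|^2$ is at least $\lambda_0(k-\sqrt{2Jk})$. Letting $k\to\infty$ proves the lemma with $\lambda=\lambda_0/2$.
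\end{proof}

In a family of unitary representations with a uniform gap for each simple factor, matrix coefficients of smooth vectors decay exponentially, uniformly in terms of Sobolev norms \cite[Theorem 3.4]{KM2}. After mollifying at scale $e^{-c|g|}$, this gives
\begin{equation}\label{eq:mix}
 \Big|\int f_1\,R_gf_2\,dm-\int f_1\,dm\int f_2\,dm\Big|\le Ce^{-c|g|}\|f_1\|_\Lip\|f_2\|_\Lip .
\end{equation}

The gap also provides a test for generation.

\begin{lem}\label{lem:section}
There is $\gep_0=\gep_0(G)>0$ with the following property. Let $\gL\le\gC$, let $s:\gO\to\gL\backslash G$ be a measurable section of the projection, and put $E_g=\{x:s(xg)\ne s(x)g\}$. If the average of $m(E_h)$ over $h\in B_2$ is at most $\gep_0$, then $\gL=\gC$.
\end{lem}

\begin{proof}
The unit vector $f=v^{-1/2}1_{s(\gO)}\in L^2(\gL\backslash G)$ satisfies $\langle R_gf,f\rangle=1-m(E_g)$. So $g\mapsto m(E_g)$ is continuous and symmetric. It is subadditive because $E_{gh}\subset E_g\cup E_hg^{-1}$. Averaging $m(E_h)\le m(E_{hh'})+m(E_{h'})$ over $h'\in B_1$ gives $m(E_h)\le C\gep_0$ for all $h\in B_1$.

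We claim that $m(E_g)\le C\gep_0$ for all $g\in G$. For simple $G$ this follows from property (T). Otherwise let $g\in G_j$ and $h\in B_1\cap G_i$, with $i\neq j$. As $g$ and $h$ commute, if neither $x$ nor $xg$ lies in $E_h$, then $x\in E_g$ exactly when $xh\in E_g$. Lemma \ref{lem:gap}, applied to $1_{E_g}-m(E_g)$, therefore gives
$$
 m(E_g)(1-m(E_g))\le C\gep_0 .
$$
For small $\gep_0$, continuity and the connectedness of $G_j$ force $m(E_g)\le2C\gep_0$ on $G_j$. The claim follows by subadditivity.

Thus $\langle R_gf,f\rangle\ge3/4$ for all $g$. The projection $\overline f$ of $f$ to the invariant vectors lies in the closed convex hull of the orbit of $f$, so $\|\overline f\|^2\ge3/4$. But $\|\overline f\|^2=1/[\gC:\gL]$.
\end{proof}

\subsection{Stabilizers are in general position}
We write $\gd_i$ for the component of $\gd\in G$ in $G_i$.

\begin{lem}\label{lem:separated}
Let $L\ge1$. For all $x$ outside a set of measure at most $e^{-L}$, every nontrivial $\gd\in\gC_x\cap B_L$ satisfies $\dist(\gd_i,1)\ge e^{-CL}$ for all $i$.
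\end{lem}

\begin{proof}
Let $O(h,\eta)$ be the set of $x$ such that $\gC_x$ has a nontrivial element at distance less than $\eta$ from $h$. By weak uniform discreteness \cite{Ge3,GLM}, there is $\eta_0=\eta_0(G)>0$ with $m(O(1,\eta_0))\le1/2$. We first find $\eta=\eta(G)>0$ such that
\begin{equation}\label{eq:34}
 m(O(h,\eta))\le3/4\quad\text{for all }h\in G.
\end{equation}
If $\dist(h,1)<\eta_0/2$, any $\eta\le\eta_0/2$ will do. For the remaining $h$, the maximum of $\dist(g^{-1}hg,h)$ over $g\in B_1$ is at least some fixed $\eta_1\in(0,\eta_0/2)$. Otherwise the conjugations by a sequence of such elements would tend to the identity uniformly on $B_1$, and the sequence would tend to $1$, because $G$ is adjoint. Since $B_1$ is connected, we can choose $g\in B_1$ with $\dist(g^{-1}hg,h)=\eta_1$.

Take $\eta$ small compared with $\eta_1$. If $x\in O(h,\eta)\cap O(h,\eta)g$, then $\gC_x$ has an element near $h$ and one near $g^{-1}hg$. They are distinct and less than $\eta_0$ apart, so $x\in O(1,\eta_0)$. Hence $2m(O(h,\eta))-1\le1/2$, which is \eqref{eq:34}.

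Now fix $i$, and write $G=G_i\times G'$ and $\gd=\gd_i\gd'$. Cover $B_L\cap G'$ by $e^{CL}$ balls of radius $\eta/4$ in $G'$, and let $h$ be one of the centers. Let $O$ be the set of $x$ for which some nontrivial $\gd\in\gC_x\cap B_L$ has
$$
 \dist(\gd',h)<\eta/4,\qquad\dist(\gd_i,1)<e^{-C_3L}.
$$
Let $U$ be the open ball of radius $e^{-C_1L}$ about $1$, and take $a\in G_i$ with $|a|=C_2L$. The element $a$ commutes with $\gd'$. So $OUaU\subset O(h,\eta)$, provided that $C_1$ is large and $C_3$ is large in terms of $C_2$. The functions
$$
 f_1=\max\big(0,1-e^{C_1L}\dist(\cdot,O)\big),\qquad f_2=\min\big(1,e^{C_1L}\dist(\cdot,OUa)\big)
$$
then satisfy $f_1R_af_2=0$, $\int f_1\ge m(O)$ and $\int f_2\ge1/4$. By \eqref{eq:mix}, $m(O)\le Ce^{(2C_1-cC_2)L}$. Take $C_2$ large and sum over $h$ and $i$.
\end{proof}

For $\ga\in\Pi$ let $\phi_\ga(g)$ be the component of $\tau(g)\be$ of weight $2\rho-\ga$. Let $w\in N^-$, and let $Y$ be the $\mathfrak g_{-\ga}$-component of $\log w$. Since $\ga$ is simple, $\phi_\ga(w)=d\tau(Y)\be$, and the norm of this vector is comparable to $\|Y\|$. For $p\in P$, the vector $\phi_\ga(gp)$ is $\phi_\ga(g)$ times a nonzero scalar of modulus at most $e^{2|p|}$.

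\begin{lem}\label{lem:generic}
Let $L\ge1$. For all $z\in\gO$ outside a set of measure at most $Ce^{-L}$, every nontrivial $\gd\in\gC_z\cap B_L$ satisfies $\|\phi_\ga(\gd)\|\ge e^{-CL}$ for all $\ga\in\Pi$.
\end{lem}

\begin{proof}
Let $\ga$ be a simple root of $G_i$ and put $\Phi(\gd)=\max_{g\in B_1}\|\phi_\ga(g^{-1}\gd g)\|$. We claim that $\Phi(\gd)=0$ implies $\gd_i=1$.

Indeed, by analyticity $\phi_\ga$ then vanishes at every conjugate $\tilde\gd$ of $\gd$, hence on $P\tilde\gd P$, and hence on its closure. Let $s_\ga$ be the reflection in $\ga$. The cell $Ps_\ga P$ contains $\exp(\mathfrak g_{-\ga}\setminus\{0\})$, where $\phi_\ga\neq0$, so it is not contained in that closure. By the closure relations for Bruhat cells \cite[\S3]{BT}, $\tilde\gd$ lies in the parabolic subgroup generated by $P$ and the other simple reflections. This subgroup does not contain $G_i$, so neither does the normal closure of $\gd$. The claim follows.

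The function $\Phi$ is continuous and semialgebraic on the closed semialgebraic set $G\subset\mathrm{End}(\mathfrak g)$. The \L ojasiewicz inequality \cite[2.6.2, 2.6.6]{BCR} gives
$$
 \|\gd_i-1\|^{C_1}\le Ce^{C|\gd|}\,\Phi(\gd).
$$
Moreover, the functions $g\mapsto\phi_\ga(g^{-1}\gd g)$ lie in one finite dimensional space of analytic functions. By the sublevel set estimate for such spaces \cite[Proposition 3.4]{KM1} and compactness,
$$
 \vol\{g\in B_1:\|\phi_\ga(g^{-1}\gd g)\|<\eta\,\Phi(\gd)\}\le C\eta^{c}\qquad(\eta>0).
$$

Write a random $z$ as $xg$, with $x\in\gO$ and $g\in B_1$ independent and uniform. Discard the exceptional set of Lemma \ref{lem:separated} for $L+2$. For the remaining $x$ the group $\gC_x$ is $e^{-CL}$-separated. So it has at most $e^{CL}$ nontrivial elements $\gd$ in $B_{L+2}$, and each of them has $\Phi(\gd)\ge e^{-CL}$. A union bound, with $\eta=e^{-C_2L}$ and $C_2$ large, finishes the proof.
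\end{proof}

\subsection{The main proposition}
Call a set $S\subset G$ {\it coarse} if $S=S'B_1$ with $S'$ compact and nonempty. For independent uniform $x\in\gO$ and $g\in S$, let $\omega(S)$ be the probability that $xg=xg'$ for some $g'\in S\setminus\{g\}$. Define
$$
 \omega_L=\sup\{\omega(S):S\subset B_L\text{ coarse}\}.
$$

\begin{prop}\label{prop:main}
For $L\ge1$ and $v\ge2$,
$$
 \omega_L\le C\Big(\frac{L^r}{(\log v)^{r-1}}+e^{-L}\Big).
$$
\end{prop}

\begin{proof}
Put $T=c_1\log v$, where $c_1=c_1(G)$ is small. We will choose a small $\gep=\gep(G)$, and then $Q$ large in terms of $\gep$. Constants written $c$, $C$ or $C_j$ depend on neither. Suppose that a coarse set $S\subset B_L$ has
\begin{equation}\label{eq:contra}
 \omega:=\omega(S)\ge Q\,(L^rT^{1-r}+e^{-L}).
\end{equation}
Since $\omega\le1$, both $L$ and $T/L$ are as large as we wish in terms of $\gep$.

\medskip
\noindent{\bf Step 1: An almost $P$-invariant function.}
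Let $\mu$ be the law of $\exp(H)\,u^+k$, with three independent factors. Here $H$ is uniform in $\{T\le\ga(H)\le2T\text{ for all }\ga\in\Pi\}$ and $k$ is uniform in $K$. The element $u^+\in N$ has a fixed smooth compactly supported density, invariant under conjugation by $Z_K(A)$. Then $\mu$ is absolutely continuous and supported in $B_{CT}$.

Left translation by $Z_K(A)$ preserves $\mu$. Left translation by a bounded element of $A$ changes it by $O(1/T)$ in total variation. So does a bounded element of $N$, which is contracted by a factor $e^{-T}$ when moved past $\exp(H)$. Every $p\in P$ is a product of at most $C(1+|p|)$ bounded elements of $P$, because $P$ acts properly and transitively on $X$.

Let $F(x)=F(x,\cdot)$ be the density, with respect to $m$, of the image of $\mu$ under $g\mapsto xg$. We have shown that
\begin{equation}\label{eq:P}
 \|F(xp)-F(x)\|_1\le C(1+|p|)/T\qquad(x\in\gO,\ p\in P).
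\end{equation}

\medskip
\noindent{\bf Step 2: A coupling built from the overlaps.}
Set
$$
 \beta(g)=\max(0,1-\dist(g,S))+e^{-3|g|},\qquad W(x,g)=\sum_{\gd\in\gC_x}\beta(\gd g).
$$
As $S$ is coarse, boundedly many right translates of $S$ cover its $1$-neighborhood. With \eqref{eq:vol} this gives $\int\beta\le C\vol(S)$. The first summand of $\beta$ is supported in $B_{L+C}$, where the second is at least $e^{-CL}$. So multiplying $g$ by $h$ on either side changes $\log\beta(g)$ by at most $e^{CL}\dist(h,1)$.

Choose $x$ according to $m$, and independently choose $g$ with density proportional to $\beta$. Then let $g'=\gd g$, where $\gd\in\gC_x$ is chosen with probability $\beta(\gd g)/W(x,g)$. Since $W(x,\gd g)=W(x,g)$, the law of $(x,g,g')$ is symmetric in $g$ and $g'$. Since $1\le\beta\le2$ on $S$, we have $\BP(g'\ne g)\ge c\,\omega$.

Write $g=up$ and $g'=u'p'$ in $N^-P$, and put $z=xu$, $z'=xu'$ and $w=u^{-1}u'$. Both $z$ and $z'$ have law $m$, and
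\begin{equation}\label{eq:two}
 z'=zw,\qquad z'p'=zp .
\end{equation}
Call $(g,g')$ {\it tame} if $u,u',p,p'\in B_{C_1L}$ and, for each $\ga\in\Pi$, the $\mathfrak g_{-\ga}$-component of $\log w$ has norm at least $e^{-C_1L}$.

For large $C_1$, the probability that $g\ne g'$ and the pair is not tame is at most $Ce^{-L}$. To see this, note that $\BP(|g|>3L)\le Ce^{-L}$ and that $g$ has bounded density. Haar measure on $B_{3L}$ projects to a $K$-invariant measure on $G/P$. So Lemma \ref{lem:GK}(ii) gives $u,p\in B_{CL}$ outside an event of probability $Ce^{-L}$, and by symmetry the same holds for $u',p'$. If $g\ne g'$, then $wp'p^{-1}$ is a nontrivial element of $\gC_z$. Lemma \ref{lem:generic}, with $CL$ in place of $L$, now gives the lower bounds for $\log w$. By \eqref{eq:contra}, the tame pairs have probability at least $c\,\omega$.

\medskip
\noindent{\bf Step 3: Averaging along a wall.}
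Fix $\ga\in\Pi$, and let $Y(w)$ be the component of $\log w$ in $\mathfrak g_{-\ga}\oplus\mathfrak g_{-2\ga}$. For tame pairs, $e^{-CL}\le\|Y(w)\|\le e^{CL}$. Fix $H_\ga\in\mathfrak a$ with $\ga(H_\ga)=1$. For some integer $j$ with $|j|\le CL$, the element $b=\exp(jH_\ga)$ satisfies $1\le\|\Ad(b^{-1})Y(w)\|\le e^2$.

By the pigeonhole principle there are one such $b$, a vector $Y_\ga\in\mathfrak g_{-\ga}\oplus\mathfrak g_{-2\ga}$ with $1\le\|Y_\ga\|\le e^2$, and a set $\mathcal E$ of tame pairs of probability at least $c_\gep\omega/L$, such that
$$
 \|\Ad(b^{-1})Y(w)-Y_\ga\|\le\gep\quad\text{on }\mathcal E .
$$
Put $u_\ga=\exp Y_\ga$ and $\chi=\max(0,1-e^{C_2L}\dist(\cdot,\mathcal E))$, a function on $G\times G$. The identity $uph=u(php^{-1})p$ shows that the Bruhat coordinates are $e^{CL}$-Lipschitz within distance $e^{-CL}$ of a tame pair. So for large $C_2$, on the support of $\chi$ we still have $u,u',p,p'\in B_{CL}$, and the last display holds with $2\gep$.

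Let $q=\BE\chi(g,g')$. Then $q\ge c_\gep\omega/L\ge e^{-2L}$. Let $\varphi$ and $\varphi'$ be the densities of the images of $\chi\,d\BP$ under $z$ and $z'$. They take values in $[0,1]$ and have integral $q$. We claim that they are $e^{CL}$-Lipschitz. Indeed, $\varphi(z)$ is the $\beta$-average over $g$ of $\psi(zu(g)^{-1},g)$, where
$$
 \psi(x,g)=\sum_{\gd\in\gC_x}\chi(g,\gd g)\,\frac{\beta(\gd g)}{W(x,g)} .
$$
Only those $g$ with $g,u(g)\in B_{CL}$ contribute. Replacing $x$ by $xh$ replaces $\gd g$ by $h^{-1}(\gd g)(g^{-1}hg)$. This changes each value of $\chi$, and the logarithm of each weight $\beta/W$, by at most $e^{CL}\dist(h,1)$. The weights sum to $1$, so the claim follows for $\varphi$, and by symmetry for $\varphi'$.

Let $\mathcal A$ be the set of elements $b\exp(-H)$ such that $\ga(H)=0$ and, for each other simple root $\ga'$, the number $\ga'(H)$ is a positive integer multiple of $C_3L$ not exceeding $\gep T$. Then $\#\mathcal A\ge c(\gep T/L)^{r-1}$. For $a\in\mathcal A$ and large $C_3$, the map $\Ad(a^{-1})$ shrinks $\log w-Y(w)$ to norm at most $e^{-L}$. Hence $\dist(a^{-1}wa,u_\ga)\le C\gep$ on the support of $\chi$.

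Now sample $(x,g,g')$ from $q^{-1}\chi\,d\BP$, choose $a\in\mathcal A$ uniformly and independently, and set $\xi=za$ and $\xi'=z'a$. By \eqref{eq:two}, $\xi'=\xi\,a^{-1}wa$. Also $\xi'=\xi\,a^{-1}pp'^{-1}a$, and here the last factor lies in $P\cap B_{C\gep T}$. With \eqref{eq:P} we get
\begin{equation}\label{eq:close}
 \dist(\xi',\xi u_\ga)\le C\gep,\qquad\|F(\xi')-F(\xi)\|_1\le C\gep .
\end{equation}
The density of $\xi$ is the average over $a\in\mathcal A$ of $q^{-1}R_{a^{-1}}\varphi$. Distinct $a,a'\in\mathcal A$ satisfy $|a^{-1}a'|\ge cC_3L$. By \eqref{eq:mix}, the variance of this density is at most
$$
 \frac1{q\,\#\mathcal A}+q^{-2}e^{(C-cC_3)L},
$$
with $c$ and $C$ independent of $C_3$. Fix $C_3$ so large that the second term is at most $e^{-L}$. By \eqref{eq:contra}, $q\,\#\mathcal A\ge c_\gep Q$. So for large $Q$ the law of $\xi$ is within $\gep$ of $m$ in total variation. The same holds for $\xi'$.

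For a bounded measurable function $\Psi$ on $\gO\times\gO$ put $I(\Psi)=\iint\Psi F\,dm\,dm$. Let $R_g$ act on the first variable, and let $\|\Psi\|_\Lip=\sup_y\|\Psi(\cdot,y)\|_\Lip$. Up to errors of at most $C\gep\|\Psi\|_\Lip$, the preceding paragraph and \eqref{eq:close} give
$$
 I(\Psi)\approx\BE\langle\Psi(\xi',\cdot),F(\xi')\rangle\approx\BE\langle\Psi(\xi u_\ga,\cdot),F(\xi)\rangle\approx I(R_{u_\ga}\Psi).
$$
That is, the inequality
\begin{equation}\label{eq:weak}
 |I(R_g\Psi)-I(\Psi)|\le C\gep\|\Psi\|_\Lip\quad\text{for all }\Psi
\end{equation}
holds for $g=u_\ga$, for each $\ga\in\Pi$.

\medskip
\noindent{\bf Step 4: The contradiction.}
By \eqref{eq:P}, inequality \eqref{eq:weak} also holds on any fixed compact subset of $P$. It passes, with a larger constant, to products of boundedly many bounded elements. Each $u_\ga$ lies in a fixed compact subset of $Ps_\ga P$. So \eqref{eq:weak} holds for fixed representatives of the simple reflections, then for the longest Weyl element, and then on any fixed compact subset of $N^-$. Since $N^-P$ is a neighborhood of $1$ and $G$ is connected, it holds for all $g\in B_2$.

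Let $\overline F$ be the average of $R_gF$ against a fixed smooth probability density supported in $B_1$. For $h\in B_1$ put $D=R_h\overline F-\overline F$. Smoothness of the density gives $\|R_gD-D\|_1\le C\dist(g,1)$, and \eqref{eq:weak} gives $|\iint\Psi D|\le C\gep\|\Psi\|_\Lip$. Take for $\Psi$ the sign of $D$, mollified in the first variable at scale $\sqrt\gep$. We obtain $\|D\|_1\le C\sqrt\gep$.

The functions $f_y=\overline F(\cdot,y)^{1/2}$ therefore satisfy
$$
 \int\|f_y\|^2dm(y)=1,\qquad\int\|R_hf_y-f_y\|^2dm(y)\le C\sqrt\gep\quad(h\in B_1).
$$
Each $f_y$ is supported in $yB_{CT}$, which has measure at most $1/2$ when $c_1$ is small. So the variance of $f_y$ is at least $\|f_y\|^2/2$, and Lemma \ref{lem:gap} yields $\lambda/2\le C\sqrt\gep$. This is false for small $\gep$. Hence \eqref{eq:contra} fails.
\end{proof}

\subsection{From few overlaps to few generators}
The following lemma counts the ways to replace an edge by a path of length two.

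\begin{lem}\label{lem:lens}
Let $\ell,s\ge1$ and $g\in G$ satisfy $\gD(g)\ge2\ell$ and $c_0s\ge2\ell$. Then
$$
 \vol\{h\in Z_s:|g^{-1}h|\le|g|+s-\ell+1\}\ge c\,\ell^{n-1}s^{r-1}e^{2s-\ell}.
$$
\end{lem}

\begin{proof}
Let $a$ lie in the positive chamber of $A$, with $\gD(a)\ge2\ell$. Then $e^{-2|a|}\tau(a)$ has norm $1$ and is within $e^{-2\ell}$ of the projection to $\BR\be$. So for two such elements $a,a'$ and $k\in K$,
$$
 \|\tau(aka')\|\le e^{2|a|+2|a'|}\big(|\langle\tau(k)\be,\be\rangle|+2e^{-2\ell}\big).
$$
On the event of Lemma \ref{lem:GK}(i) this gives $|aka'|\le|a|+|a'|-\ell+1$. Apply this to the Cartan components of $g^{-1}$ and $h$, and use the left $K$-invariance of $Z_s$ and \eqref{eq:vol}.
\end{proof}

\begin{prop}\label{prop:generate}
For every $\theta<\nu-3$ there are $\gep,C>0$, depending on $G$ and $\theta$, such that $L\ge1$ and $\omega_L\le\gep$ imply $d(\gC)\le C\,v\,L^{-\theta}$.
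\end{prop}

\begin{proof}
Constants may now depend on $\theta$, which we take to be positive. By \eqref{eq:linear} we may assume that $L$ is large.

\medskip
\noindent{\bf Step 1: The scales.}
Since $\nu-3=2(r+n-2)-(r-1)$, we can choose $\eta>0$ such that $b=r+n-2-\eta$ satisfies $2b-(r-1)>\theta$. Define
$$
 b_2=-1,\qquad b_{j+1}=(b+b_j)/2 .
$$
As $b_j\to b$, there is $k$ with $2b_k-(r-1)\ge\theta$. For a large constant $D$ put $t=L/(2D^k)$ and $t_j=D^jt$. For $1\le i<j\le k$ let
$$
 s_{ij}=t_i+t_j-b_j\log t,\qquad S_{ij}=\{g\in B_{s_{ij}}:\gD(g)\ge6t_{j-1}\}\subset B_L .
$$
We claim that for $j<k$ and $g\in S_{ij}$ there is a coarse set $S(g)$ with
\begin{equation}\label{eq:lens}
 S(g)\subset S_{i,j+1}\cap gS_{j,j+1},\qquad e^{-2t_{j+1}}\vol(S(g))\ge c\,t^\eta .
\end{equation}
Take $s=s_{i,j+1}-1$ and $\ell=2t_i-b_j\log t+1$, so that $s\ge t_{j+1}$ and $t\le\ell\le3t_{j-1}$. Let $S'$ be the set in Lemma \ref{lem:lens}, and let $S(g)=S'B_1$. For $h\in S(g)$ we have $|h|\le s_{i,j+1}$ and
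$$
 |g^{-1}h|\le s_{ij}+s-\ell+2=s_{j,j+1}.
$$
Both $\gD(h)$ and $\gD(g^{-1}h)$ are at least $c_0t_{j+1}-Ct_j$, which exceeds $6t_j$ for large $D$. Finally, Lemma \ref{lem:lens} gives
$$
 e^{-2t_{j+1}}\vol(S')\ge c\,t^{\,r+n-2+b_j-2b_{j+1}}=c\,t^\eta .
$$

\medskip
\noindent{\bf Step 2: The generators.}
Let $\mathcal P_1,\dots,\mathcal P_k$ be independent Poisson processes on $\gO$, where $\mathcal P_j$ has intensity $e^{-2t_j}\vol$. Fix a measurable section $\tilde\sigma:\gO\to G$. Let $\gL$ be the subgroup of $\gC$ generated by the elements
$$
 \tilde\sigma(x)\,g\,\tilde\sigma(xg)^{-1}\qquad(i<k,\ x\in\mathcal P_i,\ g\in S_{ik},\ xg\in\mathcal P_k).
$$
By unfolding and \eqref{eq:vol}, the expected length of this list is
\begin{equation}\label{eq:count}
 \sum_{i<k}v\,e^{-2t_i-2t_k}\vol(S_{ik})\le C\,v\,t^{\,r-1-2b_k}\le C\,v\,L^{-\theta}.
\end{equation}
Put $\sigma(x)=\gL\tilde\sigma(x)\in\gL\backslash G$.

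We define when a pair $(x,g)\in\gO\times S_{ij}$ is {\it $(i,j)$-good}, by downward induction on $j$. For $j=k$ all pairs are good. For $j<k$ the pair is good if there is $h\in S_{i,j+1}\cap gS_{j,j+1}$ such that $xh\in\mathcal P_{j+1}$, the pair $(x,h)$ is $(i,j+1)$-good, and the pair $(xg,g^{-1}h)$ is $(j,j+1)$-good. This property depends only on $\mathcal P_{j+1},\dots,\mathcal P_k$. For an $(i,j)$-good pair,
\begin{equation}\label{eq:good}
 x\in\mathcal P_i\ \text{ and }\ xg\in\mathcal P_j\quad\Longrightarrow\quad\sigma(x)g=\sigma(xg).
\end{equation}
For $j=k$ this holds by the definition of $\gL$. For $j<k$, induction gives $\sigma(x)h=\sigma(xh)=\sigma(xg)g^{-1}h$.

\medskip
\noindent{\bf Step 3: Most pairs are good.}
We will use the following observation three times.
\begin{itemize}
\item[$(*)$] Let $S\subset B_L$ be coarse. For all $x$ outside a set of measure at most $4\omega_L$, every $S_0\subset S$ with $\vol(S_0)\ge\frac12\vol(S)$ has $\vol(xS_0)\ge\frac14\vol(S)$. If $x$ and $S_0$ are chosen independently of $\mathcal P_j$, then $\mathcal P_j$ misses such a set $xS_0$ with probability at most $\exp(-\frac14e^{-2t_j}\vol(S))$.
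\end{itemize}
Indeed, by Markov's inequality, outside a set of measure $4\omega_L$ at most a quarter of the elements $h\in S$ share the image $xh$ with another element of $S$. On the rest of $S$ the map $h\mapsto xh$ is injective, and so preserves volume.

Let $x$ have law $m$, independently of the processes. Let $\gep_j$ be the supremum, over $i<j$ and $g\in S_{ij}$, of the probability that $(x,g)$ is not $(i,j)$-good. Thus $\gep_k=0$.

Let $j<k$ and $g\in S_{ij}$. Let $S_0$ be the set of $h\in S(g)$ for which $(x,h)$ and $(xg,g^{-1}h)$ are both good. A given $h\in S(g)$ lies outside $S_0$ with probability at most $2\gep_{j+1}$. So $S_0$ fills at least half of $S(g)$ with probability at least $1-4\gep_{j+1}$. Since $(x,S_0)$ is independent of $\mathcal P_{j+1}$, we get from $(*)$ and \eqref{eq:lens} that
$$
 \gep_j\le4\gep_{j+1}+4\omega_L+e^{-ct^\eta}.
$$
Hence $\gep_2\le C\zeta$, where $\zeta=\omega_L+e^{-ct^\eta}+e^{-ct}$.

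\medskip
\noindent{\bf Step 4: An almost equivariant section.}
The sets $U_1=B_{t_1}$ and $U_2=Z_{t_2}B_1$ are coarse, and $e^{-2t_j}\vol(U_j)\ge ct$ by \eqref{eq:vol}. If $g_1\in B_{t_1+2}$ and $g_2\in U_2$, then $g_1^{-1}g_2\in S_{12}$, because $b_2=-1$ and $D$ is large. Call $g_2\in U_2$ {\it admissible at} $y\in\gO$ if
$$
 \vol\{g_1\in B_{t_1+2}:(yg_1,g_1^{-1}g_2)\text{ is not $(1,2)$-good}\}\le\tfrac14\vol(U_1).
$$
This depends only on $\mathcal P_3,\dots,\mathcal P_k$. For fixed $g_2$ and random $y$ it fails with probability at most $C\gep_2$. By Markov's inequality and $(*)$, with probability at least $1-C\zeta$ there is an admissible $g_2$ with $yg_2\in\mathcal P_2$. Choose one such $g_2(y)$, measurably in $y$ and $\mathcal P_2,\dots,\mathcal P_k$, and define
$$
 s(y)=\sigma(yg_2(y))\,g_2(y)^{-1}.
$$
Where there is none, put $s(y)=\sigma(y)$. Then $s$ is a section of $\gL\backslash G\to\gO$.

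Fix $h\in B_2$, and suppose that $g_2(y)$ and $g_2(yh)$ are both defined. Since $h^{-1}U_1\subset B_{t_1+2}$, for at least half of the elements $g_1\in U_1$ the two pairs
$$
 \big(yg_1,\ g_1^{-1}g_2(y)\big),\qquad\big(yg_1,\ g_1^{-1}h\,g_2(yh)\big)
$$
are both $(1,2)$-good. The set of these $g_1$ does not depend on $\mathcal P_1$. By $(*)$, outside an event of probability $C\zeta$, one of them has $yg_1\in\mathcal P_1$. Then \eqref{eq:good} gives
$$
 s(y)=\sigma(yg_1)g_1^{-1},\qquad s(yh)=\sigma(yg_1)g_1^{-1}h=s(y)h .
$$

In the notation of Lemma \ref{lem:section}, we have proved that $\BE\,m(E_h)\le C\zeta$ for all $h\in B_2$. By Markov's inequality there is a realization in which the average of $m(E_h)$ over $B_2$ is at most $3C\zeta$, and the number of generators of $\gL$ is at most three times the bound in \eqref{eq:count}. For small $\gep$ and large $L$ we have $3C\zeta\le\gep_0$, and then $\gL=\gC$.
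\end{proof}

\subsection{Concluding the proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:linear} we may assume that $v$ is large. Let $\theta=\kappa r/(r-1)<\nu-3$, and let $\gep$ be given by Proposition \ref{prop:generate}. Take $L=c(\log v)^{1-1/r}$, with $c$ small in terms of $\gep$. Proposition \ref{prop:main} gives $\omega_L\le\gep$. Hence $d(\gC)\le CvL^{-\theta}\le Cv(\log v)^{-\kappa}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:radius}]
By \eqref{eq:linear} we may assume that $R$ is large. Put $L=cR$ with $c$ small. If $x\in\gO$ does not lie over $M_{<R}$, then $\gC_x\cap B_{2L}=\{1\}$, so $g\mapsto xg$ is injective on $B_L$. Thus $\omega_L\le\vol(M_{<R})/\vol(M)$, and Proposition \ref{prop:generate} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thin}]
If $x$ lies over $M_{<R}$, there is a nontrivial $\gd\in\gC_x\cap B_{C_1R}$. For each $g\in B_1$, the elements $g$ and $\gd g$ of $S=B_{C_1R+1}$ have the same image $xg$. Therefore, for every $L\ge C_1R+1$,
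$$
 \frac{\vol(M_{<R})}{\vol(M)}\le\frac{\vol(S)}{\vol(B_1)}\,\omega_L .
$$
Apply Proposition \ref{prop:main} with $L=C_1R+1+r\log\log v$.
\end{proof}

\begin{rem}\label{rem:GS}
Theorem \ref{thm:main} also bounds the first Betti number of $\gC$ over any field. For torsion free $\gC$ and $b=\dim H_1(\gC,\mathbb F_p)$, a power of $v$ can be saved by using the Golod--Shafarevich inequality in the manner of \cite{Lu}. Such a lattice has a presentation with at most $Cv$ relators \cite{Ge1,FHR}. Adding a relator $\gamma^p$ with $\gamma\ne1$ does not change $b$, and it makes the group finite by the normal subgroup theorem \cite{Ma}. The largest $p$-quotient of this finite group has a minimal pro-$p$ presentation with $b$ generators and at most $Cv+1$ relators. So $b\le2\sqrt{Cv+1}$. We know of no analogue of this argument for $d(\gC)$.
\end{rem}

\end{document}
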